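\documentclass{article}
\usepackage{amssymb}
\usepackage{amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\vcd}{vcd}
\DeclareMathOperator{\ler}{ler}
\DeclareMathOperator{\supp}{supp}
\begin{document}

\title{On the rational dimension of boundaries of CAT(0) groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $n\geq1$ we construct a CAT(0) group whose boundary has dimension
$2n$ and rational dimension $n$. In particular, the ratio of the rational to
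the integral cohomological dimension of a group with a finite classifying
space can be less than $2/3$, and can be arbitrarily close to $1/2$.
\end{abstract}

\section{Introduction}

Suppose a group $G$ acts properly and cocompactly by isometries on a proper
CAT(0) space $X$. The topological type of the boundary $\partial X$ is not
determined by $G$ (\cite{CK}), and it is a basic problem to find out which
compacta occur. Swenson (\cite{Sw}) showed that $\partial X$ has finite
dimension, and Geoghegan-Ontaneda (\cite{GO}) showed that its \v{C}ech
cohomology is non-zero in that dimension. Plaut (\cite{Pl}) gave conditions on
the spaces of directions of $X$ that force a connected boundary to be pointed
$1$-movable. We also pass from links to boundaries, but our subject is
dimension rather than shape. We ask how far the rational cohomological
dimension $\dim_{\Q}\partial X$ can fall below the covering dimension
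$\dim\partial X$.

If $G$ is torsion-free and $X$ is a polyhedral complex, then for every field
$F$
\begin{equation}
\dim\partial X=\cd G-1\quad\text{and}\quad\dim_{F}\partial X=\cd_{F}G-1.
\label{BMF}
\end{equation}
These formulas originate with Bestvina-Mess (\cite{BM}); for this setting see
\cite{Be1} and \cite{Dr2}. A general compactum of rational dimension $1$ can
have any finite dimension (see \cite{Dr3}), but groups are more rigid. By
Dunwoody (\cite{Du}), a torsion-free group with $\cd_{\Q}G=1$ has $\cd G=1$.
Bestvina-Mess found a group with $\cd_{\Q}G=2$ and $\cd G=3$, and further
examples of this kind are due to Dranishnikov (\cite{Dr1}) and Dicks-Leary
(\cite{DL}). Direct powers of these groups have $\cd_{\Q}G=2n$ and $\cd G=3n$.
We know of no earlier example with a smaller ratio. The question whether $2/3$
can be beaten is due to Bestvina (see \cite{Be2}, \cite{Dr3}), and is often
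asked for hyperbolic groups. We answer it for CAT(0) groups.

\begin{theorem}
\label{Main}For every prime $p$ and every $d\geq2$ there is a finitely
generated right-angled Coxeter group $W$ with
\[
\vcd_{\Q}W=d\quad\text{and}\quad\vcd W=\vcd_{\F_{p}}W=2d-1.
\]
\end{theorem}

The commutator subgroup of $W$ is torsion-free and acts freely and cocompactly
on the Davis complex of $W$, which is a CAT(0) cube complex (\cite{Da}). So
(\ref{BMF}) gives:

\begin{corollary}
\label{bdry}For every $n\geq1$ there is a compact non-positively curved cube
complex whose universal cover $X$ satisfies $\dim\partial X=2n$ and
$\dim_{\Q}\partial X=n$.
\end{corollary}

Theorem \ref{Main} reduces to a statement about finite complexes. Let $Y$ be a
finite simplicial complex. For a set $S$ of vertices, $Y[S]$ denotes the full
subcomplex on $S$ and $Y-S$ the full subcomplex on the other vertices. The
\textit{Leray number} $\ler_{F}(Y)$ over a field $F$ is the least $d\geq0$ such
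that $\widetilde{H}_{j}(Y[S];F)=0$ for all $j\geq d$ and all $S$.

\begin{theorem}
\label{flag}Let $p$ and $q$ be distinct primes and let $d\geq2$. There is a
finite flag complex $L$ such that
\[
\ler_{\Q}(L)=\ler_{\F_{q}}(L)=d,\qquad\ler_{\F_{p}}(L)=2d-1,
\]
and $\ler_{F}(L)\leq2d-1$ for every field $F$.
\end{theorem}

Let $W$ be the right-angled Coxeter group with nerve $L$, and let $R$ be $\Z$
or a field. Then $\vcd_{R}W$ is the largest $j$ such that $\widetilde{H}
^{j-1}(L-\sigma;R)\neq0$ for some simplex $\sigma$ of $L$, possibly empty
(\cite{Da}, Section 8.5; see also \cite{Dr1}). Every full subcomplex of $L$ is
the nerve of a subgroup of $W$. Hence $\vcd_{F}W=\ler_{F}(L)$ for every field
$F$ (compare \cite{CKV}). A finite complex with non-zero integral cohomology in
some degree has non-zero cohomology over some field in that degree, so $\vcd W$
is the maximum of these numbers. Thus Theorem \ref{flag} implies Theorem
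\ref{Main}.

By Hochster's formula, $\ler_{F}(L)$ is also the Castelnuovo-Mumford regularity
of the Stanley-Reisner ring of $L$ over $F$ (\cite{KM}). Since $L$ is flag, we
obtain:

\begin{corollary}
For every prime $p$ and $d\geq2$ there is a set of squarefree quadratic
monomials whose quotient ring has regularity $d$ in characteristic $0$ and
$2d-1$ in characteristic $p$.
\end{corollary}

The complex $L$ is built by alternating two operations. The first glues cones
over a flag complex $Y$ in the pattern of a finite group, and thickens the
result to a flag complex. This is a version of a construction of Osajda
(\cite{Os}), and it raises the degree of a mod $p$ homology class by one. Away
from $p$, the homology of the result is controlled by that of certain full
subcomplexes of $Y$, one for each character of an abelian group. This is the
method used for real toric spaces by Suciu-Trevisan and Choi-Park (\cite{ST},
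\cite{CP}). If all these subcomplexes have lost their top homology, then the
Leray number does not go up, and we call $Y$ \textit{fragile}. The first
operation does not preserve fragility. Our main observation is that the second
operation, product with a long cycle, restores it. The two operations together
gain two dimensions mod $p$ and only one rationally.

\begin{example}
Let $p=2$. The construction starts with a cycle. The first operation turns it
into a thickened non-orientable surface, which gives dimensions $2$ and $3$ as
in the example of Bestvina-Mess. The product of this surface with a circle is a
fragile non-orientable $3$-manifold. Applying the first operation again gives a
group with $\vcd_{\Q}W=3$ and $\vcd W=5$, whose boundary has dimension $4$ and
rational dimension $2$.
\end{example}

\begin{remark}
Our groups contain $\Z^{2}$ when $d\geq3$, so we do not settle Bestvina's
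question for hyperbolic groups. We also do not know whether the ratio can go
below $1/2$. In particular, we do not decide whether boundaries of rational
dimension $1$ can have arbitrarily large dimension.
\end{remark}

\section{Posets and cycles}

All complexes and posets are finite, and the homology of a poset is that of its
order complex. In this section coefficients lie in a field $F$. A subset $U$ of
a poset $X$ is an \textit{up-set} if it contains $X_{>c}=\{c':c'>c\}$ for every
$c\in U$. The complement of an up-set is a \textit{down-set}. A chain lies in
an up-set as soon as its least element does. So the order complex of a union of
up-sets is the union of their order complexes.

The first lemma is a poset form of the familiar description of Leray numbers by
links (\cite{KM}).

\begin{lemma}
\label{links}Let $d\geq1$ and suppose that $H_{j}(X_{>c})=0$ for all $c\in X$
and $j\geq d$. Then $H_{j}(U)=0$ for every up-set $U$ and every $j>d$. If also
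$H_{d}(X)=0$, then $H_{d}(U)=0$ for every up-set $U$.
\end{lemma}

\begin{proof}
Let $c$ be a minimal element of an up-set $U$. The order complex of $U$ is
obtained from that of $U\setminus\{c\}$ by coning off $X_{>c}$. Therefore
$H_{j}(U\setminus\{c\})\rightarrow H_{j}(U)$ is injective for $j=d$ and
bijective for $j>d$. By removing minimal elements one at a time we can pass
from $X$ to $U$, and from $U$ to the empty set. Both statements follow.
\end{proof}

\begin{definition}
A poset $X$ is $d$-Leray if $H_{j}(U)=0$ for every up-set $U$ and every
$j\geq d$. A down-set $D$ in a $d$-Leray poset is good if
$H_{d}(X,X\setminus D)=0$.
\end{definition}

\begin{lemma}
\label{good}Let $X$ be a $d$-Leray poset, $d\geq2$.

\begin{enumerate}
\item If $D$ is good then $H_{d-1}(X\setminus D)\rightarrow H_{d-1}(X)$ is injective.

\item Any union of good down-sets is good.

\item Suppose $X=D_{1}\cup\dots\cup D_{T}$, where the $D_{t}$ are down-sets and
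all $D_{s}\cap D_{t}$ are good. If $z\in H_{d-1}(X)$ is in the image of
$H_{d-1}(X\setminus D_{t})$ for every $t$, then $z=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first part follows from the exact sequence of the pair. Write
$h_{j}(D)=H_{j}(X,X\setminus D)$. Since $X$ is $d$-Leray, $h_{d+1}(D)=0$ for
every down-set $D$. For two down-sets there is the relative Mayer-Vietoris
sequence
\[
h_{j+1}(D\cap D')\rightarrow h_{j}(D\cup D')\rightarrow h_{j}(D)\oplus
h_{j}(D').
\]
Taking $j=d$ proves the second part.

For the third part put $E_{t}=D_{1}\cup\dots\cup D_{t}$. By the second part
$E_{t-1}\cap D_{t}$ is good, so $h_{d-1}(E_{t})$ injects into $h_{d-1}
(E_{t-1})\oplus h_{d-1}(D_{t})$. By hypothesis $z$ maps to zero in each
$h_{d-1}(D_{t})$. By induction it maps to zero in each $h_{d-1}(E_{t})$, and
$h_{d-1}(E_{T})=H_{d-1}(X)$.
\end{proof}

Let $L$ be a flag complex with vertex set $V$ and let $T\geq4$ be even. We
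write $L\boxtimes C_{T}$ for the flag complex with vertex set $V\times\Z/T$ in
which distinct vertices $(g,t)$ and $(g',t')$ are adjacent when $g,g'$ are
equal or adjacent and $t-t'\in\{0,\pm1\}$. The \textit{slices} of a set
$S\subset V\times\Z/T$ are the sets $S_{t}=\{g:(g,t)\in S\}$.

\begin{lemma}
\label{cycle}For every $S$ and $j$ there is an exact sequence
\begin{multline*}
\bigoplus_{t}H_{j}(L[S_{t}\cup S_{t+1}])\rightarrow H_{j}((L\boxtimes
C_{T})[S])\\
\rightarrow\bigoplus_{t}H_{j-1}(L[S_{t}])\rightarrow\bigoplus_{t}
H_{j-1}(L[S_{t}\cup S_{t+1}])
\end{multline*}
whose last map is $(z_{t})\mapsto(z_{t}-z_{t+1})$. Consequently, if
$\ler_{F}(L)\geq2$ then $\ler_{F}(L\boxtimes C_{T})=\ler_{F}(L)+1$, and if
$H_{j}(L)\neq0$ then $H_{j+1}(L\boxtimes C_{T})\neq0$.
\end{lemma}

\begin{proof}
Let $M_{t}$ be the full subcomplex on the vertices of $S$ with second
coordinate $t$ or $t+1$. Every simplex lies in some $M_{t}$ because $T\geq4$.
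The projection $M_{t}\rightarrow L[S_{t}\cup S_{t+1}]$ is a homotopy
equivalence, since the preimage of each closed simplex is a simplex. The
$M_{t}$ with $t$ even are disjoint, as are those with $t$ odd. The two unions
intersect in the disjoint union of the $L[S_{t}]$. After changing the signs of
alternate summands, the Mayer-Vietoris sequence is the one displayed.

The sequence shows that the Leray number goes up by at most one. If all the
slices $S_{t}$ are equal, then every constant family $(z,\dots,z)$ is in the
kernel of the last map. This gives the remaining statements.
\end{proof}

\section{Coset complexes}

From now on $p$ and $q$ are fixed distinct primes and $k=\F_{q}$.

\begin{definition}
A labelled complex is a flag complex $Y$, with vertex set $V$, together with
two functions to finite sets: a coloring $\kappa:V\rightarrow I$ that gives
adjacent vertices different colors, and an arbitrary labelling $\ell
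:V\rightarrow\Lambda$. A set $Z\subset V$ is admissible if there are non-empty
sets $B_{i}\subset\Lambda$, $i\in I$, with
\[
Z=\{v:\ell(v)\in B_{\kappa(v)}\}.
\]
For $d\geq2$, we say $Y$ is $d$-fragile if $\ler_{k}(Y)\leq d$ and
$H_{d-1}(Y-Z;k)=0$ for every admissible $Z$.
\end{definition}

Let $m\geq2$, let $A=\F_{p}^{m}$, and let $\pi:A\rightarrow\F_{p}^{2}$ be the
projection to the first two coordinates. Put
\[
A^{\ast}=A\setminus\ker\pi\quad\text{and}\quad\Phi=A^{I}.
\]
A \textit{brick} in $\Phi$ is a product $\prod_{i}b_{i}$ in which each $b_{i}$
is a point or an affine line with direction in $A^{\ast}$. A \textit{box} is a
product $\prod_{i}R_{i}$ in which each $R_{i}$ is a coset of a subspace
$H_{i}\leq A$ with $\pi(H_{i})=\F_{p}^{2}$. Note that $\Phi$ is itself a box.

Until the end of the proof of Proposition \ref{coset}, $Y$ is a $d$-fragile
complex with colors in $I$ and labels in $A^{\ast}$. Adding isolated vertices
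does not affect homology in positive degrees, so we may assume that every label
occurs in every color. Let $\lambda(v)\in\Phi$ have coordinate $\ell(v)$ in
position $\kappa(v)$ and $0$ elsewhere. Let $\mathcal{S}$ be the poset of
simplices of $Y$, including the empty one. Let $\Sigma$ be the set of vectors
in $\F_{p}^{V}$ whose support belongs to $\mathcal{S}$.

We will compute with the abelian group $\Phi$. To obtain a flag complex we need
a larger group, and the next lemma provides one that has the same vanishing
properties mod $q$.

\begin{lemma}
\label{group}There are a finite group $G$, a surjective homomorphism
$G\rightarrow\Phi$, written $g\mapsto\overline{g}$, and elements $\gamma_{v}\in
G$ of order $p$, with the following properties.

\begin{enumerate}
\item The kernel $N$ of $G\rightarrow\Phi$ is a $q$-group, and $\overline
{\gamma}_{v}=\lambda(v)$.

\item If $u$ and $v$ are adjacent then $\gamma_{u}$ and $\gamma_{v}$ commute.

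\item Write $\gamma^{x}=\prod_{v}\gamma_{v}^{x_{v}}$ for $x\in\Sigma$. If
$x,y,z\in\Sigma$ and $\gamma^{x}\gamma^{y}\gamma^{z}=1$, then $x+y+z=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $i\in I$ let $\Gamma_{i}$ be the free product of cyclic groups of order $p$
generated by the vertices of color $i$. The labelling defines a surjection
$\Gamma_{i}\rightarrow A$ that is injective on each factor. Its kernel $N_{i}$
is therefore a finitely generated free group, and so is residually a finite
$q$-group. Choose a characteristic subgroup $N_{i}'$ of $q$-power index in
$N_{i}$ that contains none of the finitely many non-trivial elements of the
form $u^{a}v^{b}w^{c}$, where $u,v,w$ are vertices of color $i$.

Let $G=\prod_{i}\Gamma_{i}/N_{i}'$, and let $\gamma_{v}$ be the image of $v$ in
the factor $\kappa(v)$. The first two properties are clear. A simplex has at
most one vertex of color $i$, so the $i$-th coordinate of $\gamma^{x}\gamma
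^{y}\gamma^{z}$ is the image of an element $u^{a}v^{b}w^{c}$. If this
coordinate is trivial then the element is trivial in $\Gamma_{i}$. Abelianizing
$\Gamma_{i}$ shows that $x+y+z$ vanishes on the vertices of color $i$.
\end{proof}

In particular $x\mapsto\gamma^{x}$ is injective on $\Sigma$. For $\sigma
\in\mathcal{S}$ let $G_{\sigma}=\{\gamma^{x}:\supp x\subset\sigma\}$, a
subgroup of order $p^{|\sigma|}$. A \textit{cell} is a pair $(gG_{\sigma
},\sigma)$, and the elements of $gG_{\sigma}$ are its \textit{corners}. The
cells form a poset $P$ under inclusion in both coordinates. The same definition
with $\Phi$ and the subgroups $\Phi_{\sigma}$ spanned by $\lambda(\sigma)$
gives a poset $\overline{P}$. We note three immediate facts.

\begin{itemize}
\item If $c=(gG_{\sigma},\sigma)$ then $P_{>c}$ is the poset of non-empty
simplices of the link of $\sigma$. Since $Y$ is flag, this link is a full
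subcomplex of $Y$.

\item The corners of a cell of $P$ project onto a brick in $\Phi$.

\item The $q$-group $N$ meets no conjugate of $G_{\sigma}$ non-trivially, so it
acts freely on the cells and on the chains of $P$. The quotient is
$\overline{P}$.
\end{itemize}

The \textit{coset complex} $L=L(Y)$ is the flag complex with vertex set $G$ in
which $g$ is adjacent to $g\gamma^{x}$ for each non-zero $x\in\Sigma$. For
$S\subset G$ let $U(S)\subset P$ be the up-set of cells that have a corner in $S$.

\begin{lemma}
\label{thick}There are homotopy equivalences $L[S]\rightarrow U(S)$, for
$S\subset G$, that commute with inclusions. Moreover, $Y$ is isomorphic to a
full subcomplex of $L$.
\end{lemma}

\begin{proof}
The corners of a cell span a simplex of $L$. We claim that for each simplex
$\alpha$ of $L$ there is a least cell $f(\alpha)$ whose corners include
$\alpha$. After a left translation we may assume $1\in\alpha$, so that every
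vertex of $\alpha$ has the form $\gamma^{x}$. If $\gamma^{x},\gamma^{y}
\in\alpha$ then $\gamma^{-x}\gamma^{y}=\gamma^{z}$ for some $z\in\Sigma$, and
$y-x=z$ by Lemma \ref{group}. Thus any vertex of $\supp x\setminus\supp y$ is
adjacent to any vertex of $\supp y\setminus\supp x$. It follows that the
vertices in all these supports are pairwise adjacent, so they form a simplex
$\sigma\in\mathcal{S}$. The cells with corner $1$ are the pairs $(G_{\tau}
,\tau)$, and $\alpha\subset G_{\tau}$ if and only if $\sigma\subset\tau$. This
proves the claim.

The map $f$ is order preserving from the non-empty simplices of $L[S]$ to
$U(S)$. For $c\in U(S)$, the simplices with $f(\alpha)\leq c$ are the non-empty
sets of corners of $c$ lying in $S$, and these form a contractible poset. By
Quillen's fibre lemma (\cite{Qu}, Proposition 1.6), $f$ is a homotopy equivalence.

Finally, Lemma \ref{group} shows that for $u\neq v$ the vertices $\gamma_{u}$
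and $\gamma_{v}$ are distinct, and are adjacent in $L$ exactly when $u$ and $v$
are adjacent in $Y$.
\end{proof}

For $Z\subset\Phi$ let $D(Z)\subset P$ be the down-set of cells all of whose
corners project into $Z$. The next lemma is where fragility is used.

\begin{lemma}
\label{box}If $R$ is a box then $H_{j}(P,P\setminus D(R);k)=0$ for all $j\geq d$.
\end{lemma}

\begin{proof}
Let $\overline{D}\subset\overline{P}$ be the set of cells with all corners in
$R$. The chain complex of $(P,P\setminus D(R))$ consists of free $kN$-modules,
and its coinvariants form the chain complex of $(\overline{P},\overline
{P}\setminus\overline{D})$. Since $N$ is a $q$-group, the module $kN$ has a
filtration whose quotients are copies of the trivial module $k$. So the first
complex has a filtration whose quotients are copies of the second. It therefore
suffices to prove the vanishing for $(\overline{P},\overline{P}\setminus
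\overline{D})$. We may translate so that $R$ is a subgroup $H=\prod_{i}H_{i}$,
and we may replace $k$ by its algebraic closure.

The relative chain complex $C$ has a basis consisting of the chains whose least
element lies in $\overline{D}$. Such a chain has a type $\sigma_{0}
\subsetneq\dots\subsetneq\sigma_{j}$ in $\mathcal{S}$ with $\lambda(\sigma
_{0})\subset H$. The group $H$ permutes the chains of a given type
transitively, with stabilizer $\Phi_{\sigma_{0}}$. As $p\neq q$, the complex
$C$ is the direct sum of its isotypic parts $e_{\chi}C$, where $\chi$ runs over
the characters of $H$ and $e_{\chi}$ is the corresponding idempotent. Put
\[
Z_{\chi}=\{v\in V:\lambda(v)\in\ker\chi\}.
\]
The chains of a given type contribute one dimension to $e_{\chi}C$ if
$\sigma_{0}\subset Z_{\chi}$, and contribute nothing otherwise. Hence the poset
map $\sigma\mapsto(\Phi_{\sigma},\sigma)$, followed by $e_{\chi}$, induces an
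isomorphism from the chain complex of $(\mathcal{S},\mathcal{S}_{\chi})$ to
$e_{\chi}C$, where $\mathcal{S}_{\chi}=\{\sigma:\sigma\not\subset Z_{\chi}\}$.
The poset $\mathcal{S}$ has a least element, and $\sigma\mapsto\sigma\setminus
Z_{\chi}$ deformation retracts $\mathcal{S}_{\chi}$ onto the poset of non-empty
simplices of $Y-Z_{\chi}$. Therefore
\[
H_{j}(C)\cong\bigoplus_{\chi}\widetilde{H}_{j-1}(Y-Z_{\chi}).
\]

Now $H_{i}\cap\ker\chi$ has codimension at most one in $H_{i}$, and $\pi
(H_{i})=\F_{p}^{2}$. So the set $B_{i}=A^{\ast}\cap H_{i}\cap\ker\chi$ is
non-empty for every $i$. This shows that $Z_{\chi}$ is admissible. Since $Y$ is
$d$-fragile, every summand vanishes when $j\geq d$.
\end{proof}

\begin{proposition}
\label{coset}Let $Y$ be $d$-fragile and let $L=L(Y)$.

\begin{enumerate}
\item The poset $P$ is $d$-Leray over $k$, and $D(R)$ is good for every box
$R$. Also $\ler_{k}(L)\leq d$.

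\item If $F$ is a field, $n\geq2$ and $\ler_{F}(Y)\leq n$, then $\ler_{F}
(L)\leq n+1$.

\item If $n\geq2$ and $H_{n-1}(Y;\F_{p})\neq0$, then $H_{n}(L;\F_{p})\neq0$.

\item $\ler_{F}(L)\geq\ler_{F}(Y)$ for every field $F$.
\end{enumerate}
\end{proposition}

\begin{proof}
Lemma \ref{box} with $R=\Phi$ gives $H_{d}(P;k)=0$. Each $P_{>c}$ has the
homology of a full subcomplex of $Y$. So $P$ is $d$-Leray by Lemma \ref{links},
and the rest of the first part follows from Lemmas \ref{box} and \ref{thick}.
The second part follows from Lemmas \ref{links} and \ref{thick}, and the fourth
from Lemma \ref{thick}.

For the third part, let $w$ be a mod $p$ chain in $\mathcal{S}$ that represents
a non-zero element of $H_{n}(\mathcal{S},\mathcal{S}\setminus\{\varnothing
\})\cong H_{n-1}(Y)$. For $g\in G$ define $\iota_{g}:\mathcal{S}\rightarrow P$
by $\iota_{g}(\sigma)=(gG_{\sigma},\sigma)$, and let $z=\sum_{g}\iota_{g}(w)$.
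Each simplex of $\partial w$ is a chain with least element $\sigma_{0}
\neq\varnothing$. Its image under $\iota_{g}$ depends only on the coset
$gG_{\sigma_{0}}$, whose size is divisible by $p$. Hence $\partial z=0$. Let
$c$ be the minimal cell $(\{1\},\varnothing)$. The image of $z$ in
\[
H_{n}(P,P\setminus\{c\})\cong H_{n}(\mathcal{S},\mathcal{S}\setminus
\{\varnothing\})
\]
is the class of $w$. So $H_{n}(P;\F_{p})\neq0$, and $L\simeq P$ by Lemma
\ref{thick}.
\end{proof}

It remains to label $L\boxtimes C_{T}$ so that it is $(d+1)$-fragile. Put
\[
I'=(\F_{p}^{2})^{I}\times\Z/2,\qquad T=2p^{m},
\]
and define $\kappa':\Phi\times\Z/T\rightarrow I'$ by applying $\pi$ in each
coordinate of $\Phi$ and reducing $t$ mod $2$. It is important that $I'$ does
not depend on $m$. Given $\ell':\Phi\times\Z/T\rightarrow\Lambda$, we define
admissible subsets of $\Phi\times\Z/T$ by the same formula as before, using
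$\kappa'$ and $\ell'$.

\begin{lemma}
\label{random}Let $I$ and $\Lambda$ be non-empty finite sets. If $m$ is large
enough, there is a function $\ell':\Phi\times\Z/T\rightarrow\Lambda$ such that
the slices $Z_{t}\subset\Phi$ of every admissible set $Z$ have the following properties.

\begin{enumerate}
\item For all $s,t\in\Z/T$, every brick in $Z_{s}\cap Z_{t}$ is contained in a
box that lies in $Z_{s}\cap Z_{t}$.

\item Every brick in $\Phi$ is contained in some $Z_{t}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume $m\geq4$. We first show that every brick $b$ lies in $p^{m-2}$ boxes of
size $p^{2|I|}$, any two of which intersect exactly in $b$. By taking products,
it is enough to find $p^{m-2}$ affine planes in $A$ that map bijectively under
$\pi$ and pairwise intersect exactly in $b_{i}$. We may assume $0\in b_{i}$.
Write $A=\F_{p}^{2}\oplus E$, where $E=\ker\pi$ is identified with the field of
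order $p^{m-2}$, and fix $\theta\in E\setminus\F_{p}$. If $b_{i}=\{0\}$, use
the planes
\[
\{(x,(x_{1}+\theta x_{2})w):x\in\F_{p}^{2}\},\qquad w\in E.
\]
If $b_{i}$ is the line spanned by $e\in A^{\ast}$, choose $u\in\F_{p}^{2}$
independent of $\pi(e)$ and use the planes spanned by $e$ and $(u,w)$, for
$w\in E$.

Now choose the values of $\ell'$ independently and uniformly at random. Given a
function $a:I'\rightarrow\Lambda$, say that $x\in\Phi$ is \textit{marked at
time }$t$ if $\ell'(x,t)=a(\kappa'(x,t))$. Every admissible set contains all
the marked pairs for some $a$. So it suffices that the following two statements
hold for all $a$, all bricks $b$, and all $s,t$.

\begin{itemize}
\item There is a box $R\supset b$ such that every point of $R\setminus b$ is
marked at both times $s$ and $t$.

\item There is a time at which every point of $b$ is marked.
\end{itemize}

Let $\varepsilon=|\Lambda|^{-2p^{2|I|}}$, which does not depend on $m$. Each of
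the $p^{m-2}$ boxes found above satisfies the first statement with probability
at least $\varepsilon$, and these events are independent. Each of the $T$ times
satisfies the second statement with probability at least $\varepsilon$, again
independently. There are at most $p^{2m|I|}$ bricks. So the probability that
some statement fails is at most
\[
|\Lambda|^{|I'|}\,p^{2m|I|}\left(  T^{2}(1-\varepsilon)^{p^{m-2}
}+(1-\varepsilon)^{T}\right)  ,
\]
which tends to $0$ as $m\rightarrow\infty$.
\end{proof}

\begin{proposition}
\label{induct}For every $d\geq2$ there is a finite set $I_{d}$ with the
following property. For every non-empty finite set $\Lambda$ there is a
$d$-fragile complex $Y$, with colors in $I_{d}$ and labels in $\Lambda$, such that

\begin{enumerate}
\item $\ler_{F}(Y)\leq2d-2$ for every field $F$,

\item $H_{2d-3}(Y;\F_{p})\neq0$, and

\item $\ler_{\Q}(Y)\geq d$.
\end{enumerate}
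\end{proposition}

\begin{proof}
For $d=2$ take a cycle of length $4|\Lambda|$, colored alternately with two
colors, and labelled so that every label occurs in each color. An admissible
set is non-empty, so removing it destroys $H_{1}$. The three listed properties
are clear.

Suppose the statement holds for $d$. Put $I=I_{d}$ and $I_{d+1}=I'$, and let
$\Lambda$ be given. First choose $m$ and $\ell'$ by Lemma \ref{random}. Then
use the inductive hypothesis to choose a $d$-fragile complex $Y$, with colors
in $I$ and labels in $A^{\ast}$, that has the three listed properties. Let
$L=L(Y)$ and
\[
Y'=L\boxtimes C_{T}.
\]
By Proposition \ref{coset} and Lemma \ref{cycle}, we have $\ler_{k}(Y')\leq
d+1$, and $Y'$ has the three listed properties with $d+1$ in place of $d$.

Give the vertex $(g,t)$ the color $\kappa'(\overline{g},t)$ and the label
$\ell'(\overline{g},t)$. Adjacent vertices with different second coordinates
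have different colors because $T$ is even. If $g$ and $g'$ are adjacent in $L$,
then some coordinate of $\overline{g}-\overline{g}'$ is a non-zero multiple of
an element of $A^{\ast}$, so $(g,t)$ and $(g',t)$ also have different colors.
Thus $Y'$ is a labelled complex.

An admissible set of vertices of $Y'$ is the preimage of an admissible set
$Z\subset\Phi\times\Z/T$. Let $S$ be the complement of this preimage. We must
show that $H_{d}(Y'[S];k)=0$. Put $D_{t}=D(Z_{t})$, so that $U(S_{t}
)=P\setminus D_{t}$.

Let $c$ be a cell in $D_{s}\cap D_{t}=D(Z_{s}\cap Z_{t})$. Its corners project
onto a brick in $Z_{s}\cap Z_{t}$. By Lemma \ref{random} there is a box $R$
with $c\in D(R)\subset D_{s}\cap D_{t}$. So $D_{s}\cap D_{t}$ is a union of
good down-sets, and it is good by Lemma \ref{good}.2. This includes the case
$s=t$. By the second part of Lemma \ref{random}, the sets $D_{t}$ cover $P$.

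Since $\ler_{k}(L)\leq d$, Lemma \ref{cycle} identifies $H_{d}(Y'[S];k)$ with
the space of families $z_{t}\in H_{d-1}(L[S_{t}];k)$ such that $z_{t}$ and
$z_{t+1}$ have the same image in $H_{d-1}(L[S_{t}\cup S_{t+1}];k)$. By Lemma
\ref{thick} we may regard $z_{t}$ as an element of $H_{d-1}(P\setminus
D_{t};k)$. All the $z_{t}$ then have the same image $z$ in $H_{d-1}(P;k)$. By
Lemma \ref{good}.3 we have $z=0$, and by Lemma \ref{good}.1 every $z_{t}$ is
zero. Hence $Y'$ is $(d+1)$-fragile.
\end{proof}

\medskip

\begin{proof}
[Proof of Theorem \ref{flag}]Take $m=2$. Let $Y$ be given by Proposition
\ref{induct} with $\Lambda=A^{\ast}$, and let $L=L(Y)$. By Proposition
\ref{coset}, we have $\ler_{F}(L)\leq2d-1$ for every field $F$, and
$H_{2d-2}(L;\F_{p})\neq0$. Therefore $\ler_{\F_{p}}(L)=2d-1$. The rational
Betti numbers of a finite complex are at most its mod $q$ Betti numbers, so the
same proposition gives
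\[
d\leq\ler_{\Q}(Y)\leq\ler_{\Q}(L)\leq\ler_{\F_{q}}(L)\leq d.
\]
\end{proof}

\end{document}
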